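\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ol}{\overline}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title[Power savings for transferable progressions]{Power savings for transferable polynomial progressions over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the normalised count of a progression $x+P_1(y),\dots,x+P_t(y)$ in a finite field of large characteristic changes only by a power-saving error when $y,y^2,\dots$ are replaced by independent variables, unless polynomial phases forbid this. This extends a counting theorem of Kuca to the largest possible class of progressions, and replaces the error term $\exp(-c(\log\log p)^c)$ of Altman and Sawhney by $p^{-c}$. Together with the recent quasipolynomial bounds in Szemer\'edi's theorem, it implies that subsets of $\FF_p$ lacking such a progression have size $O(p\exp(-(\log p)^c))$. For the polynomial cubes of any dimension that we consider, the bound is $O(p^{1-c})$.
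\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Bergelson and Leibman \cite{BL}, a dense set of integers contains a progression $x+P_1(y),\dots,x+P_t(y)$ with $y\neq0$ whenever the polynomials $P_i\in\ZZ[y]$ vanish at $0$. In $\FF_p$, strong density bounds follow if one can count the progressions with an error $O(p^{-c})$. Peluse \cite{Pel19} achieved this for linearly independent polynomials. Kuca \cite{Kuc19} achieved it for the progression $x,x+y,\dots,x+(m-1)y$ extended by polynomials that have no nontrivial linear combination of degree below $m$. Both results compare the progression with a linear configuration.

We prove such an estimate for every progression for which the comparison can hold. Here is a sample consequence.

\begin{theorem}\label{special}
Let $m\geqslant2$ and $d\geqslant1$. If $A\subset\FF_p$ contains no configuration
\[
\{x+n_1y+n_2y^m+\dots+n_dy^{m^{d-1}}:\ 0\leqslant n_1,\dots,n_d<m\}
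\]
with $y\ne0$, then
\[
|A|\ll\begin{cases}p^{1-c},&m=2,\\ p\exp(-(\log p)^c),&m\geqslant3,\end{cases}
\]
where $c>0$ and the implied constant depend on $m$ and $d$.
\end{theorem}

Behrend's construction \cite{Beh} shows that the second bound is optimal apart from the value of $c$.

To state the general result, let $P_i(y)=\sum_{l=1}^da_{il}y^l$, $1\leqslant i\leqslant t$, be distinct integer polynomials, and put
\begin{equation}\label{pattern}
\phi_i(x,y)=x+P_i(y),\qquad \psi_i(x,z)=x+\sum_{l=1}^da_{il}z_l.
\end{equation}
Following Altman and Sawhney \cite{AS}, we call the progression $(\phi_i)$ \emph{transferable} if, for all one-variable polynomials $F_1,\dots,F_t$ over $\QQ$,
\[
\sum_iF_i(\phi_i)=0\quad\Longrightarrow\quad\sum_iF_i(\psi_i)=0.
\]

\begin{theorem}\label{general}
If $A\subset\FF_p$ contains no instance with $y\neq0$ of a given transferable progression, then
\[
|A|\ll p\exp(-(\log p)^c),
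\]
where $c>0$ and the implied constant depend only on the progression.
\end{theorem}

Let $r_m(N)$ be the size of the largest subset of $\{1,\dots,N\}$ without a nontrivial $m$-term arithmetic progression. Theorem \ref{general} uses the bound
\begin{equation}\label{szem}
r_m(N)\leqslant C_mN\exp(-c_m(\log N)^{\varepsilon_m})\qquad(m\geqslant3,\ N\geqslant2),
\end{equation}
with $C_m,c_m,\varepsilon_m>0$, which is Theorem 1.1 of the preprint \cite{OAI}. It enters only in the last line of the deduction, where any other bound for $r_m$ could be inserted. Our main result, the following counting theorem, does not depend on it.

\begin{theorem}[Counting theorem]\label{counting}
For every transferable progression there are $c,p_0>0$ such that, if $\FF_q$ has characteristic at least $p_0$ and $f_1,\dots,f_t:\FF_q\to\CC$ are $1$-bounded, then
\begin{equation}\label{count}
\EE_{x,y\in\FF_q}\prod_{i=1}^tf_i(\phi_i(x,y))=\EE_{x\in\FF_q,\,z\in\FF_q^d}\prod_{i=1}^tf_i(\psi_i(x,z))+O(q^{-c}).
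\end{equation}
The implied constant depends only on the progression.
\end{theorem}

The hypothesis is necessary. Suppose that integer polynomials $F_i$ violate it, and take $f_i=e_q(F_i)$. Then the first average in \eqref{count} equals $1$. The polynomial $\sum F_i(\psi_i)$ is nonzero and vanishes at the origin, so in large characteristic the second average is $O(q^{-c})$ by Weyl differencing. Thus for every progression, either \eqref{count} holds or it fails even with an error $o(1)$.

The next theorem gives a supply of transferable progressions, with more precise bounds in two cases. Neither case uses \eqref{szem}.

\begin{theorem}\label{examples}
Let $\D\subset\NN^d$ be a finite set that contains the unit vectors and is closed under decreasing coordinates. Let $Q_1,\dots,Q_d\in\ZZ[y]$ vanish at $0$, and suppose that the products $Q_1^{n_1}\cdots Q_d^{n_d}$, $n\in\D$, are linearly independent. Then the progression $(x+n_1Q_1(y)+\dots+n_dQ_d(y))_{n\in\D}$ is transferable. Suppose that $A\subset\FF_p$ contains no instance of it with $y\ne0$.
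\begin{enumerate}
\item[(i)] If $\D=\{0,1\}^d$, then $|A|\ll p^{1-c}$.
\item[(ii)] If the progression is
\[
x,\ x+Q_1(y),\ \dots,\ x+(m-1)Q_1(y),\ x+Q_2(y),\ \dots,\ x+Q_d(y)
\]
with $m\geqslant3$, then $|A|\ll p\cdot r_m(N)/N$, where $N=\lfloor p^c\rfloor$.
\end{enumerate}
\end{theorem}

The progressions in the main theorem of \cite{Kuc19} are those of (ii) with $Q_1=y$, up to constant terms, which can be absorbed by translating the $f_i$. The final section of that paper asks for a counting theorem when $Q_1$ is nonlinear. Theorems \ref{counting} and \ref{examples} provide one with a power saving.

\subsection{Known results}
Power savings for three-term progressions were found by Bourgain and Chang \cite{BC}, Peluse \cite{Pel18}, and Dong, Li and Sawin \cite{DLS}, before the results of \cite{Pel19,Kuc19} described above. Kuca \cite{Kuc20} obtained qualitative asymptotics for further linearly dependent families. Leng \cite{Len24,Len23} proved quantitative ones for $x,x+P(y),x+Q(y),x+P(y)+Q(y)$.

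The closest result to ours is due to Altman and Sawhney \cite{AS}. For all transferable progressions in $\FF_p$, they proved \eqref{count} with error $O(\exp(-c(\log\log p)^c))$ and deduced the bound $|A|\ll p\exp(-c(\log\log\log p)^c)$. For bounds in the integers, see \cite{Pre,Pel20,AS,BGS}.

The argument of \cite{AS} passes through nilsequences, whose inverse and equidistribution theory incurs superpolynomial losses. We work with abstract characters, of which we require only that their multiplicative derivatives have lower degree. Such characters and the groups they form were introduced by Szegedy \cite{Sze}, and finitary versions appear in \cite{CGS}. The word ``symbol'' is borrowed from Green, Tao and Ziegler \cite{GTZ}. We develop a version of this theory in which all losses are polynomial. The first step of its inverse theorem adapts the additive quadruple and dependent random choice arguments of Gowers \cite{Gow}. As in \cite{AS}, we insert characters into the count by the device that Manners \cite{Man} calls stashing.

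The main difficulty is that substituting $P_i(y)$ into characters of different degrees can make them cancel. We handle it by sorting characters by an invariant, the \emph{arity}, which polynomial substitutions do not increase. It plays the role that the nilpotency step plays in \cite{Len23}.

\subsection{Notation, terminology, and assumptions}
We write $[m]=\{1,\dots,m\}$ and $\NN=\{0,1,\dots\}$. Inner products and $L^2$ norms are normalised by averaging, $\C$ is complex conjugation, and $e_q$ is a nontrivial additive character of $\FF_q$. We put $\tau_hf(x)=f(x+h)$, $f^{[1]}=f$ and $f^{[-1]}=\ol f$. Vectors are multiplied coordinatewise. For a nonzero scalar $\mu$ and $\beta\in\ZZ^n$, we write $\mu^\beta=(\mu^{\beta_1},\dots,\mu^{\beta_n})$. For a vector $w$ and $e\in\NN^n$, we write $w^e$ for the usual monomial. The constants $c,C>0$ may depend on the progression and may vary between occurrences.

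\section{Basic concepts}

\subsection{Gowers norms and box norms}
For $f$ on $X_1\times\dots\times X_m$, the box norm is given by
\[
\|f\|_\square^{2^m}=\EE_{x^0,x^1}\prod_{\omega\in\{0,1\}^m}\C^{|\omega|}f(x_1^{\omega_1},\dots,x_m^{\omega_m}).
\]
By the Cauchy--Schwarz inequality, it bounds the inner product of $f$ with any product of $1$-bounded functions that each omit a variable. The Gowers norm $\|f\|_{U^m}$ of a function on an abelian group is the box norm of $f(x_1+\dots+x_m)$. It satisfies $\|f\|_{U^{m+1}}^{2^{m+1}}=\EE_h\|f\ol{\tau_hf}\|_{U^m}^{2^m}$.

\begin{lemma}\label{pet}
For every progression \eqref{pattern} there are $s\geqslant1$ and $c>0$ such that, in sufficiently large characteristic and for $1$-bounded $f_i$, both averages in \eqref{count} have modulus at most $\min_i\|f_i\|_{U^{s+1}}^c+O(q^{-c})$.
\end{lemma}

For the polynomial average this is \cite[Proposition 2.2]{Pel19}, after the shift $x\mapsto x-P_1(y)$. For the linear average it is the generalised von Neumann inequality for pairwise independent forms; see \cite{GT}.

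\subsection{Counting arithmetic progressions}
Put $\Lambda_m(A)=\EE_{x,y}\prod_{n=0}^{m-1}1_A(x+ny)$. The following averaging argument is due to Varnavides \cite{Var}.

\begin{lemma}\label{varn}
If $A\subset\FF_p$ has density at least $\alpha$ and $r_m(N)<\alpha N/2$, then $\Lambda_m(A)\geqslant\alpha/(2N^2)$.
\end{lemma}

\begin{proof}
If $p\leqslant N$, the terms with $y=0$ suffice. Otherwise, for a proportion at least $\alpha/2$ of the pairs $(x,y)$, the set $\{n\in[N]:x+ny\in A\}$ has density at least $\alpha/2$. It then contains one of the at most $N^2$ nontrivial progressions in $[N]$. Each of these is contained in the set with probability $\Lambda_m(A)$.
\end{proof}

\subsection{Tame and significant quantities}\label{limit}
We prove Theorem \ref{counting} by contradiction, and use ultraproducts to keep track of polynomial losses. In Sections \ref{characters}--\ref{main} we fix a sequence of finite fields with characteristic tending to infinity, and a nonprincipal ultrafilter. The ultraproduct $\FF$ has characteristic zero, and $q$ denotes its nonstandard cardinality. Numbers, functions, measures and families over which we average are \emph{internal}, that is, ultralimits of such objects. Dimensions, degrees and the numbers of factors in products are ordinary integers.

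A number $K$ is \emph{tame} if $|K|\leqslant q^\varepsilon$ for every ordinary $\varepsilon>0$. A nonzero number is \emph{significant} if its reciprocal is tame. All complex-valued functions are assumed to have tame supremum norm. Two functions \emph{correlate} if their inner product is significant. A property holds for \emph{many} $h$ if it holds on an internal set of significant density. A \emph{tame average} of functions $g_r$ is a function $\EE_rc_rg_r$ with tame $c_r$.

An internal family of real numbers indexed by an ultraproduct of finite sets attains its maximum. So if all its members are tame, or all are significant, they are so uniformly. If an average of a function is significant, then so are many of its values, and the converse holds for nonnegative functions. We use these facts without comment.

\section{Deriving the upper bounds}

\begin{proof}[Proof of Theorem \ref{general}]
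Let $A$ have density $\alpha>0$. With $f_i=1_A$, the polynomial average in \eqref{count} is at most $1/p$, so the linear average is $O(p^{-c})$.

Choose $H\geqslant1$ with $|a_{il}|\leqslant H$, and let $m=2H+1$. Put $\alpha_0=\alpha$ and $\alpha_{l+1}=\alpha_l/(4N_l^2)$, where $N_l$ is least with $r_m(N_l)<\alpha_lN_l/2$. If $B$ has density at least $\alpha_l$, then by Lemma \ref{varn} the set $\bigcap_{|n|\leqslant H}(B-nz)$ has density at least $\alpha_{l+1}$ for a proportion at least $\alpha_{l+1}$ of $z\in\FF_p$. Using this once for each of $z_1,\dots,z_d$, we find that the linear average is at least $\alpha_d^{d+1}$. Hence $\alpha_d\ll p^{-c}$. By \eqref{szem} we have $\alpha_d\geqslant\exp(-C\log^C(3/\alpha))$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
The $Q_l$ are linearly independent, so after a linear change of variables the forms $\psi_i$ become $x+n\cdot z$, $n\in\D$. Suppose that $F=\sum_{n\in\D}F_n(x+n\cdot z)$ is nonzero and vanishes on $z=Q(y)$. Differentiating in $x$ as often as needed, we may assume that $F$ depends on $z$ alone. For $n\notin\D$, the operator
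\[
\prod_{l=1}^d\prod_{0\leqslant a<n_l}(\partial_{z_l}-a\partial_x)
\]
annihilates every summand of $F$, because each $n'\in\D$ has $n_l'<n_l$ for some $l$. Thus $\partial_z^nF=0$, and $F$ is a combination of the monomials $z^n$ with $n\in\D$. This contradicts the independence hypothesis, so the progression is transferable.

Let $A$ have density $\alpha$. In case (i), Theorem \ref{counting} gives $\alpha^{2^d}\leqslant\|1_A\|_{U^d}^{2^d}\ll p^{-c}$. In case (ii) it gives $\alpha^{d-1}\Lambda_m(A)\ll p^{-c_0}$ for some $c_0>0$. If $\alpha>2r_m(N)/N$, then $\alpha>1/N$, and Lemma \ref{varn} yields $N^{-d-2}\ll p^{-c_0}$. This is false for $N=\lfloor p^c\rfloor$ when $c$ is small and $p$ is large.
\end{proof}

For Theorem \ref{special}, take $Q_l=y^{m^{l-1}}$ and $\D=\{0,\dots,m-1\}^d$. The products in Theorem \ref{examples} are then distinct powers of $y$, so Theorems \ref{general} and \ref{examples}(i) apply.

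\section{Characters of higher degree}\label{characters}

\subsection{Characters and symbols}
A \emph{space} is a finite-dimensional vector space $V$ over $\FF$. It is \emph{split} if it comes with a decomposition $V_1\times\dots\times V_m$ into \emph{slots}. A function on a split space is \emph{admissible} if, whenever all slots but one are fixed, its Fourier transform in the remaining slot has tame $\ell^1$ norm. On an unsplit space every function is admissible. A linear map $L:U\to V$ is admissible if $U$ is unsplit, or if both spaces are split and $L$ maps each slot into a slot. Admissible functions are closed under products, conjugation, translation, tame averages and composition with admissible maps.

We say that $g$ is \emph{generated} by a collection $\mathcal S$ of functions if, for every complex measure $\nu$ of tame total variation with $\int g\,d\nu$ significant, some $g'\in\mathcal S$ has $\int g'\,d\nu$ significant. Thus a factor $g$ in a significant average may be replaced by a member of $\mathcal S$, even when its argument ranges over a sparse set. Generation is transitive, and a tame average is generated by its terms.

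Let $\B_0$ consist of the tame constants. For $j\geqslant1$ we make three definitions, recursively.
\begin{itemize}
\item A \emph{character of degree $j$} is an admissible $\chi$ with $\|\chi\|_2$ significant and $\chi\ol{\tau_h\chi}\in\B_{j-1}$ for all $h$.
\item Its \emph{symbol} $[\chi]$ is the set of admissible $g$ with $g\ol{\tau_h\chi}\in\B_{j-1}$ for all $h$.
\item $\B_j=\B_j(V)$ is the set of admissible functions generated by the members of symbols of degree $j$.
\end{itemize}
A symbol of degree $1$ consists of the tame multiples of one additive character. A \emph{frame} for a symbol $\sigma$ is a family $(g_r)$ in $\sigma$ such that $\EE_r|g_r|^2$ is a significant constant function. For example, the translates of $\chi$ form a frame for $[\chi]$.

\begin{lemma}\label{basic}
Let $j\geqslant1$.
\begin{enumerate}
\item[(i)] $\B_j$ contains $\B_{j-1}$. It is closed under products, conjugation, translation, tame averages and composition with admissible maps.
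\item[(ii)] Symbols are closed under translation and tame averages. A member of $\sigma$ with significant $L^2$ norm is a character with symbol $\sigma$.
\item[(iii)] The symbols of degree $j$ form an abelian group $\Sigma_j(V)$ with zero element $\B_{j-1}$. If $g\in\sigma$ and $g'\in\sigma'$, then $gg'\in\sigma+\sigma'$ and $\ol g\in-\sigma$. An admissible $L:U\to V$ induces, functorially, a homomorphism $L^*:\Sigma_j(V)\to\Sigma_j(U)$ with $g\circ L\in L^*\sigma$.
\item[(iv)] If a member of $\sigma$ correlates with a member of $\sigma'$, then $\sigma=\sigma'$.
\item[(v)] Let $(g_{l,r})_r$ be a frame for $\sigma_l$. Every $g\in\sum_l\sigma_l$ is a tame average of functions $b\prod_lg_{l,r_l}$ with $b\in\B_{j-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction, $\B_{j-1}$ has the closure properties in (i). This gives the first sentence of (ii). If $g,g'\in[\chi]$, then
\[
g\ol{g'}=\|\chi\|_2^{-2}\,\EE_h(g\ol{\tau_h\chi})\,\ol{(g'\ol{\tau_h\chi})}\in\B_{j-1},
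\]
which gives the second. In particular, two symbols with a common member of significant norm are equal.

Given characters $\chi,\chi'$, averaging over $h$ shows that some $\chi\tau_h\chi'$ has significant norm. It is a character, and its symbol contains $gg'$ for all $g\in[\chi]$, $g'\in[\chi']$. This defines the sum. Similarly, some $(\tau_h\chi)\circ L$ is a character, and it defines $L^*[\chi]$. The identities required in (iii) hold because in each case suitable translates give the two sides a common member of significant norm. The zero element is $[1]=\B_{j-1}$. Now (i) follows from the definition of generation, with products treated one factor at a time.

In (iv), some $g\in\sigma-\sigma'$ has significant mean. The constant $\EE_h\tau_hg$ lies in $\sigma-\sigma'$, so this symbol is zero. For (v), multiply $g$ by the constant $\prod_l\EE_r|g_{l,r}|^2$ and take $b=g\prod_l\ol{g_{l,r_l}}$.
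\end{proof}

\subsection{An inverse theorem}
Being a character is not an internal property, and we shall need internal families of characters. This is the purpose of the map $\kappa_j$ below.

\begin{lemma}\label{inverse}
For each space $V$ and each $j\geqslant1$ there is an internal map $\kappa_j$ from functions on $V$ to $[1,\infty]$ with the following properties.
\begin{enumerate}
\item[(i)] If $\kappa_j(\chi)$ is tame, then $\chi$ is a character of degree $j$.
\item[(ii)] Suppose that $g$ is admissible and that $f\ol{\tau_hg}$ correlates with an element of $\B_{j-1}$ for many $h$. Then $f$ correlates with some $\chi$ for which $\kappa_j(\chi)$ is tame.
\end{enumerate}
\end{lemma}

The identity
\begin{equation}\label{derive}
\|g\|_2^2\langle f,g\rangle=\EE_h\langle f\ol{\tau_hg},\,g\ol{\tau_hg}\rangle
\end{equation}
shows that (ii) applies whenever $f$ correlates with a member $g$ of a symbol of degree $j$. So if every member of an internal family $(f_h)$ correlates with an element of $\B_j$, there is an internal family of characters $\chi_h$ correlating with $f_h$. Indeed, we can choose $\chi_h$ to minimise $\kappa_j(\chi)+|\langle f_h,\chi\rangle|^{-1}$ up to a factor of $2$.

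\begin{proof}
For $j=1$, the hypothesis says that $\EE_h|\langle f,\tau_hg\rangle|^2$ is significant. By Parseval's identity, $f$ has a significant Fourier coefficient. Let $\kappa_1$ be $1$ on additive characters and $\infty$ elsewhere.

Now let $j\geqslant2$. By induction there are characters $b_h$ of degree $j-1$, for $h$ in a set $E_0$ of significant density, and unimodular $c_h$, such that $\langle f,c_hb_h\tau_hg\rangle$ is positive and significant. Write $\sigma_h=[b_h]$.

\emph{Step 1: additive structure.} The function $(x,x+h)\mapsto1_{E_0}(h)c_hb_h(x)$ on $V\times V$ has significant box norm. Expand this norm and fix one variable. We obtain $h_0$ such that, for many $(h,u)$, the points $h,h+u,h_0,h_0+u$ lie in $E_0$ and
\begin{equation}\label{quad}
\EE\,b_h\ol{b_{h+u}}\,\tau_{h-h_0}(\ol{b_{h_0}}b_{h_0+u})
\end{equation}
is significant. Let $\Gamma$ be the corresponding internal set of pairs $(h,h+u)$. By Lemma \ref{basic}(iv), for $(h,v)\in\Gamma$ the symbol $\sigma_h-\sigma_v$ depends only on $v-h$.

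Let $E_v=\{h:(h,v)\in\Gamma\}$, and let $\delta(h,h')$ be the density of those $v$ for which $h,h'\in E_v$. With the convention $0/0=0$, the quantity
\begin{equation}\label{drc}
\EE_{h,h'}1_{E_v}(h)1_{E_v}(h')/\delta(h,h')
\end{equation}
has average at most $1$ over $v$. So we can choose $E=E_v$ of significant density with \eqref{drc} tame. The admissible function
\begin{equation}\label{chi}
\chi=\EE_h1_E(h)c_hb_h\tau_hg
\end{equation}
correlates with $f$.

\emph{Step 2: for any $a\in V$, a function $F$ correlating with $\chi\ol{\tau_a\chi}$ correlates with an element of $\B_{j-1}$.} For many pairs $h,h'\in E$, the function $F$ correlates with
\[
b_h\ol{\tau_ab_{h'}}\cdot\tau_hg\,\ol{\tau_{h'+a}g}.
\]
Since \eqref{drc} is tame, many of these pairs have $\delta(h,h')$ significant. We therefore have many triples $(h,h',v)$ with $h,h'\in E_v$. Fix $v-h$ and $v-h'$ so that many $h$ remain. For these $h$, all the functions $B_h=b_h\ol{\tau_ab_{h'}}$ lie in one symbol $[\eta]$ of degree $j-1$. Moreover $F$ correlates with $B_h\tau_hg'$, where $g'=g\ol{\tau_{h'-h+a}g}$ is independent of $h$. Insert the constant $\EE_r|\tau_r\eta|^2$ and fix $r$. Then $F\ol{\tau_r\eta}\,\ol{\tau_hg'}$ correlates with $B_h\ol{\tau_r\eta}\in\B_{j-2}$ for many $h$. By induction, $F\ol{\tau_r\eta}$ correlates with a character of degree $j-1$, which proves the claim.

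\emph{Step 3: smoothing.} By \eqref{derive} and Step 2, for many $h$ the function $f\ol{\tau_h\chi}$ correlates with a character $b_h'$ of degree $j-1$, chosen internally. Hence $f$ correlates with
\begin{equation}\label{chiprime}
\chi'=\EE_hc_h'b_h'\tau_h\chi
\end{equation}
for suitable $|c'_h|\leqslant1$, where $c_h'=0$ for the other $h$. For $a\in V$ we have
\[
\chi'\ol{\tau_a\chi'}=\EE_u\EE_hB_{h,u}\,\tau_h(\chi\ol{\tau_{a+u}\chi})\qquad\text{with }B_{h,u}\in\B_{j-1}.
\]
Suppose that this has significant integral against a measure $\nu$ of tame total variation, and fix a suitable $u$. The integral is then $\EE_yF(y)(\chi\ol{\tau_{a+u}\chi})(y)$, where $F(y)=\int B_{y-x,u}(x)\,d\nu(x)$ has tame supremum norm. By Step 2 we may replace $\chi\ol{\tau_{a+u}\chi}$ by some $b\in\B_{j-1}$. Since $\EE_hB_{h,u}\tau_hb\in\B_{j-1}$, this proves that $\chi'\ol{\tau_a\chi'}\in\B_{j-1}$. So $\chi'$ is a character.

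Finally, let $\kappa_j(\chi')$ be the least integer $K\geqslant1$, or $\infty$ if there is none, such that $\chi'$ is given by \eqref{chi} and \eqref{chiprime} for some data in which the following are at most $K$:
\begin{itemize}
\item the supremum norm of $g$ and, in the split case, its $\ell^1$ Fourier norms;
\item the numbers $\kappa_{j-1}(b_h)$, $\kappa_{j-1}(b_h')$ and \eqref{drc};
\item $\|\chi'\|_2^{-1}$ and the reciprocal moduli of \eqref{quad} on $\Gamma$.
\end{itemize}
The proof that $\chi'$ is a character used only the tameness of these quantities.
\end{proof}

\begin{lemma}\label{gowers}
Let $j\geqslant0$. If $f$ correlates with an element of $\B_j$, then $\|f\|_{U^{j+1}}$ is significant. The converse holds for admissible $f$. For $j\geqslant1$, the homomorphism on $\Sigma_j$ that forgets a splitting is injective.
\end{lemma}

\begin{proof}
The case $j=0$ is trivial, and we use induction. For the first claim, take $g$ in a symbol and use $|\langle f,g\rangle|^2=\EE_h\langle f\ol{\tau_hf},g\ol{\tau_hg}\rangle$. For the second, use Lemma \ref{inverse} with $g=f$. If a character on a split space lies in the unsplit $\B_{j-1}$, then its $U^j$ norm is significant. It therefore correlates with the split $\B_{j-1}$, and its symbol is zero.
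\end{proof}

\subsection{Symbols are homogeneous polynomials}

\begin{lemma}\label{poly}
Each $\Sigma_j(V)$ is a vector space over $\QQ$. If $\sigma\in\Sigma_j(V)$ and $U$ is unsplit, there is a symmetric $\QQ$-multilinear map $\Phi:\mathrm{Hom}(U,V)^j\to\Sigma_j(U)$ with $L^*\sigma=\Phi(L,\dots,L)$.
\end{lemma}

\begin{proof}
Take all spaces unsplit, and let $\sigma=[\chi]$. By Lemma \ref{gowers}, the function $\prod_{\omega\in\{0,1\}^{j+1}}\C^{|\omega|}\chi(x+\omega\cdot h)$ on $V^{j+2}$ has significant mean, so its symbol is zero. Pulling this relation back shows that all differences of order $j+1$ of the map $L\mapsto L^*\sigma$ vanish. Consequently
\[
\Phi_0(L_1,\dots,L_j)=\sum_{\omega\in\{0,1\}^j}(-1)^{j-|\omega|}(\omega_1L_1+\dots+\omega_jL_j)^*\sigma
\]
is symmetric and additive in each argument.

The same vanishing, applied to coordinate projections, writes any symbol of degree $l<j$ on $V^j$ as a sum of symbols pulled back from proper subproducts. By Lemma \ref{basic}(v) and induction on $l$, every element of $\B_{j-1}(V^j)$ is generated by products of functions that each omit a variable.

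Let $P(\sigma)\in\Sigma_j(V^j)$ be the value of $\Phi_0$ at the $j$ projections $V^j\to V$. If $P(\sigma)=0$, then $\chi(x_1+\dots+x_j)$ is also generated by such products. It correlates with itself, and hence with one of them. So $\|\chi\|_{U^j}$ is significant and $\sigma=0$. Thus $P$ is injective.

For an integer $n\ne0$, additivity gives $P((n\,\mathrm{id})^*\sigma)=n^jP(\sigma)$, whence $(n\,\mathrm{id})^*\sigma=n^j\sigma$. By Lemma \ref{gowers}, this holds on split spaces too. As $n\,\mathrm{id}$ is invertible, so is multiplication by $n$ on $\Sigma_j(V)$. It also follows that $\Phi_0(L,\dots,L)=j!\,L^*\sigma$, and we take $\Phi=\Phi_0/j!$.
\end{proof}

\section{Multilinear forms}

\subsection{Forms}
Let $M_m=\Sigma_m(\FF\times\dots\times\FF)$, where the space is split into $m$ slots. A member of a symbol $T\in M_m$ is called an \emph{$m$-form}. For linear forms $\ell_a$ on a space, we write $T(\ell_1,\dots,\ell_m)$ for the pullback of $T$.

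\begin{lemma}\label{expand}
Let $V$ be split into $m$ slots, with coordinates chosen in each.
\begin{enumerate}
\item[(i)] Every element of $\B_j(V)$ is generated by products of forms in at most $j$ variables, each evaluated at coordinates from distinct slots. If $j>m$, then $\B_j(V)=\B_m(V)$.
\item[(ii)] For $T\in M_m$, the symbol $T(\ell_1,\dots,\ell_m)$ is additive in each $\ell_a$.
\item[(iii)] A character with symbol $T\in M_m$ has significant box norm if and only if $T=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma=[\chi]\in\Sigma_j(V)$. For many values of the other slots, $\chi$ has significant $L^2$ norm on the slot $V_a$. By admissibility it then has a significant Fourier coefficient there. Hence $\chi(v)\ol{\chi(v+h)\chi(v+h')}\chi(v+h+h')$ has significant mean on $V\times V_a^2$, and its symbol is zero. It follows that $\Phi(L_1,\dots,L_j)=0$ whenever two of the maps take values in the same slot.

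This gives (ii). Expanding $\Phi(\mathrm{id},\dots,\mathrm{id})$, it also gives $\sigma=\sum_XE_X^*\sigma$. Here $X$ runs over the sets of $j$ coordinates from distinct slots, and $E_X$ is the projection onto these coordinates. Each $E_X$ factors through the split space $\FF^j$, so (i) follows from Lemma \ref{basic}(v) and induction on $j$.

If $T=0$, then by (i) the character correlates with a product of functions that each omit a variable. Conversely, a form with significant box norm correlates with a product of functions obtained from it or its conjugate by fixing at least one variable. These lie in $\B_{m-1}$ by (i), so $T=0$.
\end{proof}

By (ii), $M_m$ is a module over the $m$-fold tensor power $R_m=\FF\otimes_\QQ\dots\otimes_\QQ\FF$. Here $\lambda\in\FF^m$ is identified with $\lambda_1\otimes\dots\otimes\lambda_m$ and acts by pullback under $u\mapsto\lambda u$.

\begin{lemma}\label{positive}
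Every $T\in M_m$ contains a character $\Theta_T$ with the following property. If $\lambda^{(n)}\in(\FF^\times)^m$ and $\epsilon_n=\pm1$ satisfy $\sum_n\epsilon_n\lambda^{(n)}T=0$, then $\EE_u\prod_n\Theta_T(\lambda^{(n)}u)^{[\epsilon_n]}$ is positive and significant.
\end{lemma}

\begin{proof}
Write $T=[\theta]$ and put $\Theta_T(u)=\EE_r\prod_{\omega\in\{0,1\}^m}\C^{m-|\omega|}\theta(r+\omega u)$. The factors with $\omega\ne(1,\dots,1)$ lie in $\B_{m-1}$, so $\Theta_T\in T$. The average in the lemma equals
\[
\EE_{(r_n)}\Big\|u\mapsto\prod_n\theta(r_n+\lambda^{(n)}u)^{[\epsilon_n]}\Big\|_\square^{2^m}.
\]
The product has symbol zero, and it has significant $L^2$ norm for many $(r_n)$. Lemma \ref{expand}(iii) now applies. The relation $T-T=0$ shows that $\|\Theta_T\|_2$ is significant.
\end{proof}

\subsection{Multiplying variables together}
For $\mu\in\FF$, let $[\mu]_a\in R_m$ have $\mu$ in position $a$ and $1$ elsewhere. Let $I_{ab}$ be the ideal generated by all $[\mu]_a-[\mu]_b$. For a surjection $\pi:[n]\to[m]$, put
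\[
u^\pi=\Big(\prod_{\pi(a)=b}u_a\Big)_{b\in[m]}.
\]
The map $u\mapsto u^\pi$ induces a ring homomorphism $\pi:R_n\to R_m$ with kernel $I_\pi=\sum_{\pi(a)=\pi(b)}I_{ab}$. This ideal depends only on the partition of $[n]$ into the fibres of $\pi$. In the next three proofs we write $g_\mu=(\mu,\mu^{-1},1,\dots,1)$, so that $1-g_\mu$ is a unit times $[\mu]_1-[\mu]_2$.

\begin{lemma}\label{iota}
There is an injective homomorphism $\iota_\pi:M_m\to M_n$ such that $\theta(u^\pi)\in\iota_\pi S$ for all $\theta\in S$. It satisfies $r\iota_\pi S=\iota_\pi(\pi(r)S)$ for $r\in R_n$, and its image consists of the elements annihilated by $I_\pi$.
\end{lemma}

\begin{proof}
We construct $\iota_\pi$ by induction on $n$, the case $n=1$ being trivial. The function $\theta(u^\pi)$ is admissible. It has significant norm if $\theta$ does, since the distribution of $u^\pi$ is within $O(1/q)$ of uniform. We must show that $\theta(u^\pi)\ol{\theta'((u+h)^\pi)}\in\B_{n-1}$ for $\theta,\theta'\in S$ and $h\in\FF^n$.

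Consider the split space whose $b$-th slot has a coordinate $v_X$ for each nonempty $X\subset\pi^{-1}(b)$. Our function arises from a function $G$ on this space by substituting $v_X=\prod_{a\in X}u_a$. By Lemma \ref{expand}(ii), the symbol of $G$ is a sum of terms $S'(v_{X_1},\dots,v_{X_m})$ in which some $X_b$ is a proper subset of $\pi^{-1}(b)$. By Lemmas \ref{basic}(v) and \ref{expand}(i), $G$ is generated by products of forms, each evaluated at coordinates $v_X$ whose sets $X$ are disjoint and do not cover $[n]$. After the substitution, each factor lies in $\B_{n-1}$ by induction. This defines $\iota_\pi$. Its additivity and the formula for $r\iota_\pi S$ follow from the definition.

For the remaining claims we may factor $\pi$, and so assume that $u^\pi=(u_1u_2,v)$ with $v=(u_3,\dots,u_n)$. For $\xi\neq0$, the box norm of $e_q(\xi u_1u_2)$ is $q^{-1/4}$. Let $F_{v^0,v^1}(x)=\prod_\omega\C^{|\omega|}\theta(x,v^\omega)$, whose Fourier transform has tame $\ell^1$ norm. Then
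\[
\|\theta(u^\pi)\|_\square^{2^n}=\EE_{v^0,v^1}|\EE F_{v^0,v^1}|^4+O(q^{-1/5}),\qquad\|\theta\|_\square^{2^{n-1}}=\EE_{v^0,v^1}|\EE F_{v^0,v^1}|^2.
\]
Injectivity follows from Lemma \ref{expand}(iii).

Finally, suppose that $I_{12}T=0$. By Lemma \ref{positive}, $\Theta_T$ correlates with $\EE_{\mu\ne0}\Theta_T(g_\mu u)$. For $u_1\ne0$ this equals $F(u^\pi)$, where $F(x,v)=\EE_{\mu\neq0}\Theta_T(\mu,x/\mu,v)$. By Lemma \ref{expand}(i), $F\in\B_{n-1}$. We may therefore replace $F$ by an $(n-1)$-form, and Lemma \ref{basic}(iv) puts $T$ in the image of $\iota_\pi$.
\end{proof}

\begin{lemma}\label{many}
Let $K\subset[m]$ and $T_a\in M_m$ for $a\in K$. If $\sum_{a\in K}[\mu]_aT_a=0$ for many $\mu\in\FF$, then $\prod_{b\in K\setminus\{a\}}I_{ab}$ annihilates $T_a$ for each $a$. In particular, if $(1-g_\mu)T=0$ for many $\mu$, then $I_{12}T=0$.
\end{lemma}

\begin{proof}
Let the relation hold on a set $X$ of significant density, and fix $\nu\in\FF$ and $b\in K$. For some $h$, many $x\in X$ have $\nu x+h\in X$. The relation is additive in $\mu$, so on taking differences we find many $\mu$ for which it holds at both $\mu$ and $\nu\mu$. For these $\mu$,
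\[
\sum_{a\ne b}[\mu]_a([\nu]_a-[\nu]_b)T_a=0.
\]
Now use induction on $|K|$. If $|K|=1$, use the invertibility of $[\mu]_a$ for $\mu\ne0$.
\end{proof}

The next lemma rests on the fact that a finite field has no nonzero derivation.

\begin{lemma}\label{reduced}
If $T\in M_m$ and $I_{ab}^2T=0$, then $I_{ab}T=0$. Consequently, if $J$ is a sum of products of ideals $I_{ab}$ and $J^NT=0$ for some $N\geqslant1$, then $JT=0$.
\end{lemma}

\begin{proof}
Take $(a,b)=(1,2)$, and first let $m=2$. Identify $\xi\in\FF$ with $[e_q(\xi x)]\in M_1$. By Lemma \ref{iota}, $([\mu]_1-[\mu]_2)T=\iota(\partial\mu)$ for a unique $\partial\mu\in\FF$, where $\iota:M_1\to M_2$. The map $\partial$ is additive and satisfies $\partial(\mu\nu)=\mu\,\partial\nu+\nu\,\partial\mu$. For $\mu\ne0$, the quantity
\[
\max_r\big\|\Theta_T(\mu u_1,u_2)\,\ol{(\tau_r\Theta_T)(u_1,\mu u_2)}\,e_q(-\xi u_1u_2)\big\|_\square
\]
is significant precisely when $\xi=\partial\mu$. So $\partial\mu$ is its unique maximiser, and $\partial$ is internal. Thus $\partial$ is an ultralimit of derivations of finite fields. These vanish, because $\partial\mu=\partial(\mu^q)=0$. Hence $I_{12}T=0$.

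For $m>2$, write $v=(u_3,\dots,u_m)$ and $\Theta=\Theta_T$. By Lemma \ref{positive},
\[
\EE_{u_1,u_2}\EE_{\mu,\nu\ne0}\Theta(u)\ol{\Theta(g_\mu u)\Theta(g_\nu u)}\Theta(g_{\mu\nu}u)
\]
is significant for many $v$. Fix such a $v$. Since $\Theta(\cdot,\cdot,v)\in\B_2$, we may replace the last three copies of $\Theta$ by $2$-forms. Let $\eta\in S$ be one of them. By the Gowers--Cauchy--Schwarz inequality for the action of $\FF^\times$, the same average with four copies of $\eta$ is significant. Hence $(1-g_\mu)(1-g_\nu)S=0$ for many $(\mu,\nu)$. Two applications of Lemma \ref{many} give $I_{12}^2S=0$, so $S\in\iota M_1$ by the case $m=2$. Therefore $\eta$ is generated by phases $e_q(\xi u_1u_2+\xi'u_1+\xi''u_2)$. Replacing all three forms and fixing $\mu,\nu$, we see that $\Theta(\cdot,\cdot,v)$ correlates with such a phase.

Choose the best phase for each $v$. Then $\Theta$ correlates with a product $b(u_1u_2,v)b'(u_1,v)b''(u_2,v)$. The first factor is invariant under every $g_\mu$, so the Cauchy--Schwarz inequality removes it. We find that $\Theta(u)\ol{\Theta(g_\mu u)}$ has significant box norm for many $\mu$. Lemmas \ref{expand}(iii) and \ref{many} give $I_{12}T=0$.

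For the last claim, consider each product in $J$ separately, and remove repeated factors from its $N$-th power one at a time.
\end{proof}

\subsection{Arity}
Let $J_k\subset R_m$ be the product of the ideals $I_\pi$ over all partitions of $[m]$ into at most $k$ blocks. Thus $J_0=R_m$ and $J_m=0$. The \emph{arity} of $T\in M_m$ is the least $k$ with $J_kT=0$. For example, $e_q(u_1\cdots u_m)$ has a symbol of arity $1$. More generally, $\iota_\pi S$ has arity at most $k$ for $S\in M_k$.

\begin{lemma}\label{arity}
Let $k\geqslant1$, and let $T\in M_m$ have arity at most $k$. Let $\pi$ range over the surjections $[m]\to[k]$.
\begin{enumerate}
\item[(i)] If $K\subset[m]$ and $|K|=k+1$, then $\prod_{\{a,b\}\subset K,\,a\ne b}I_{ab}$ annihilates $T$.
\item[(ii)] With $D_\pi=\prod_{\pi(a)<\pi(b)}I_{ab}$, we have $D_\pi T\subset\iota_\pi M_k$.
\item[(iii)] For some $N=N(m)$, we have $J_{k-1}^NT\subset\sum_\pi\iota_\pi M_k$.
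\end{enumerate}
\end{lemma}

\begin{proof}
The ideal in (i) and the ideal $I_\pi D_\pi$ are contained in every factor of $J_k$. So a power of each annihilates $T$, and Lemmas \ref{reduced} and \ref{iota} give (i) and (ii).

In (iii) we may assume $m\geqslant k$. Let $J^\pi$ be the product defining $J_k$ with the factor $I_\pi$ left out. Then $J^\pi T\subset\iota_\pi M_k$. Consider $\prod(I_\pi+I_{\pi'})$, taken over all pairs of distinct partitions with $k$ blocks. Each term of its expansion involves all the $I_\pi$ but at most one, so its product with $J_{k-1}$ lies in $\sum_\pi J^\pi$. Each $I_\pi+I_{\pi'}$ is the ideal of a partition with fewer than $k$ blocks, and so contains $J_{k-1}$.
\end{proof}

We next attach to such a $T$ one component for each $\pi$. Let $D=\prod_{a<b}I_{ab}\subset R_k$, and let $M_k^0$ consist of the elements of $M_k$ annihilated by $D$. By Lemma \ref{reduced}, no nonzero element of $M_k/M_k^0$ is annihilated by $D$. We can therefore form the union, under the injective restriction maps,
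\[
\widehat M_k=\bigcup_{N\geqslant0}\mathrm{Hom}_{R_k}(D^N,M_k/M_k^0).
\]
This module contains $M_k/M_k^0$, and it too has no nonzero element annihilated by $D$.

The ideal $\pi(D_\pi)$ contains a power of $D$. Define $c_\pi(T)\in\widehat M_k$ to be the map
\[
\pi(r)\mapsto\iota_\pi^{-1}(rT)\qquad(r\in D_\pi).
\]
It is well defined: we have $\pi(r')\iota_\pi^{-1}(rT)=\pi(r)\iota_\pi^{-1}(r'T)$ for $r,r'\in D_\pi$, so $\pi(r)=0$ forces $\iota_\pi^{-1}(rT)\in M_k^0$. The map $c_\pi$ is additive, and for $S\in M_k$,
\begin{equation}\label{comp}
c_\pi(rT)=\pi(r)c_\pi(T),\qquad c_\pi(\iota_\pi S)=S,\qquad c_\pi(\iota_{\pi'}S)=0
\end{equation}
whenever $\pi'$ and $\pi$ define different partitions. If $T$ is symmetric, then $c_\pi(T)$ depends only on $(|\pi^{-1}(1)|,\dots,|\pi^{-1}(k)|)$.

\begin{lemma}\label{detect}
An element $T$ of arity at most $k$ has arity less than $k$ if and only if $c_\pi(T)=0$ for all $\pi$.
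\end{lemma}

\begin{proof}
The ideal $\pi(J_{k-1})$ lies in $D$ and contains a power of $D$. So $J_{k-1}T=0$ implies $c_\pi(T)=0$. Conversely, let all components vanish, and let $r\in J_{k-1}^N$. Write $rT=\sum_\pi\iota_\pi S_\pi$, with one $\pi$ for each partition. By \eqref{comp}, each $S_\pi$ lies in $M_k^0$, so $J_{k-1}rT=0$. Lemma \ref{reduced} gives $J_{k-1}T=0$.
\end{proof}

\begin{lemma}\label{generic}
Let $S\in\widehat M_k$ and $\beta_1,\dots,\beta_n\in\ZZ^k$ be nonzero. Every internal subset of $(\FF^\times)^n$ of significant density contains a point $(\mu_l)$ with $\prod_l(1-\mu_l^{\beta_l})S\ne0$.
\end{lemma}

\begin{proof}
Choosing the $\mu_l$ one at a time reduces us to $n=1$. By evaluating $S$ at a suitable element of $D^N$, we may assume that it comes from $M_k\setminus M_k^0$. Suppose that the claim fails. Let $\beta^\pm$ be the positive and negative parts of $\beta_1$, and let $S'\in DS$. Then $(\mu^{\beta^+}-\mu^{\beta^-})S'=0$ for many $\mu$.

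Let $j=\max(|\beta^+|,|\beta^-|)$, where $|\cdot|$ is the sum of the coordinates. A set of significant density contains many $j$-dimensional additive cubes. Taking differences of order $j$, we obtain
\[
\sum_{a_1,\dots,a_j\in[k]}n_{a_1,\dots,a_j}[\nu_1]_{a_1}\cdots[\nu_j]_{a_j}S'=0
\]
for many $(\nu_1,\dots,\nu_j)$. The integer coefficients are not all zero, since $\beta^+\ne\beta^-$. Applying Lemma \ref{many} to each $\nu_l$ in turn gives $D^jS'=0$. Hence $D^{j+1}S=0$, and Lemma \ref{reduced} gives the contradiction $S\in M_k^0$.
\end{proof}

\section{Proof of Theorem \ref{counting}}\label{main}

\subsection{Averaged forms and the two main lemmas}
A symbol determines a form only up to factors of lower degree, and these factors may have larger arity. We choose a form in which they are averaged out.

Let $T\in M_m$ have arity $k\geqslant1$. Introduce a variable $\lambda_{K,a,b}\in\FF^\times$ for each $K\subset[m]$ of size $k+1$ and each pair $a<b$ in $K$. Expand
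\begin{equation}\label{mover}
\mathcal M(\lambda)=\prod_K\Big(1-\prod_{\substack{a,b\in K\\a<b}}\big(1-[\lambda_{K,a,b}]_a[\lambda_{K,a,b}^{-1}]_b\big)\Big)=\sum_n\epsilon_n\lambda^{(n)}.
\end{equation}
Here $n$ runs over the ways of choosing a nonempty set of pairs in each $K$, $\epsilon_n=\pm1$, and $\lambda^{(n)}\in(\FF^\times)^m$. We need three properties of this expression.
\begin{enumerate}
\item[(M1)] $\mathcal M(\lambda)T=T$, by Lemma \ref{arity}(i).
\item[(M2)] $\pi(\mathcal M(\lambda))=1$ for every surjection $\pi:[m]\to[k]$, because each $K$ has two points in one fibre.
\item[(M3)] The graph $G_n$ on $[m]$ formed by the chosen pairs has at most $k$ connected components, because every set of $k+1$ vertices contains an edge.
\end{enumerate}
Define
\[
\Xi_T(u)=\EE_\lambda\prod_n\Theta_T(\lambda^{(n)}u)^{[\epsilon_n]}.
\]
By (M1), $\Xi_T\in T$. By Lemma \ref{positive}, it correlates with $\Theta_T$, so it is a character.

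For each $j\geqslant1$, choose $B_j\subset[t]$ so that $(\psi_i^j)_{i\in B_j}$ is a basis of the rational span of $\psi_1^j,\dots,\psi_t^j$. A \emph{reduced product} is a function on $\FF^{d+1}$ of the form
\begin{equation}\label{redprod}
\prod_{j=1}^s\prod_{i\in B_j}\Xi_{T_{i,j}}(\psi_i+r_{i,j,1},\dots,\psi_i+r_{i,j,j}),
\end{equation}
where $T_{i,j}\in M_j$ is symmetric, $r_{i,j,a}\in\FF$, and factors with $T_{i,j}=0$ are omitted.

\begin{lemma}[Reduction]\label{reduction}
If $f_1,\dots,f_t$ lie in $\B_s$ of the unsplit space $\FF$, then $\prod_if_i\circ\psi_i$ is generated by reduced products.
\end{lemma}

\begin{lemma}[Equidistribution]\label{equi}
Let $T_i\in M_{m_i}$ be finitely many nonzero symbols of arity at most $k$. Let $A_{i,a}$ be polynomials over $\FF$ in several variables $w$, and suppose that
\[
\EE_w\prod_i\Xi_{T_i}(A_{i,1}(w),\dots,A_{i,m_i}(w))
\]
is significant. Then for all nonzero exponent vectors $\alpha_1,\dots,\alpha_k$,
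\begin{equation}\label{relation}
\sum_i\sum_{\pi}\Big(\bigotimes_{b=1}^k\operatorname{coef}_{\alpha_b}\prod_{\pi(a)=b}A_{i,a}\Big)c_\pi(T_i)=0.
\end{equation}
Here $\pi$ runs over the surjections $[m_i]\to[k]$, and $\operatorname{coef}_\alpha$ is the coefficient of $w^\alpha$.
\end{lemma}

We first deduce the theorem, and then prove the two lemmas.

\subsection{Proof of Theorem \ref{counting} assuming Lemmas \ref{reduction} and \ref{equi}}
Suppose that the theorem fails. For each $n$ there are then a field of characteristic at least $n$ and $1$-bounded functions for which the two averages in \eqref{count} differ by more than $q^{-1/n}$. Pass to the ultraproduct as in Section \ref{limit}. The difference $\Lambda(f_1,\dots,f_t)$ of the two averages is significant.

Write $\Lambda(f_1,\dots,f_t)=\langle f_1,F\rangle$, where $F$ depends only on $f_2,\dots,f_t$ and has tame supremum norm. Then $\Lambda(F,f_2,\dots,f_t)=\|F\|_2^2$ is significant, and by Lemma \ref{pet} so is $\|F\|_{U^{s+1}}$. By Lemma \ref{gowers}, we can replace $f_1$ by an element of $\B_s$ and keep $\Lambda$ significant. We do the same for $f_2,\dots,f_t$ in turn.

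Since $\phi_i(x,y)=\psi_i(x,y,\dots,y^d)$, the number $\Lambda$ is the integral of $\prod_if_i\circ\psi_i$ against a difference of two probability measures on $\FF^{d+1}$. By Lemma \ref{reduction}, some reduced product \eqref{redprod} has significant integral against this difference. This product is not empty. It has significant mean after each $\psi_i$ is replaced by $\varphi_i$, where either $\varphi=\phi$ or $\varphi=\psi$.

Let $k$ be the largest arity of any of its symbols, and let $j$ be largest such that some $T_{i,j}$ has arity $k$. Apply Lemma \ref{equi}, and expand each $\prod_{\pi(a)=b}(\varphi_i+r_{i,j',a})$ in powers of $\varphi_i$. As the $\varphi_i$ have rational coefficients and no constant term, the relations \eqref{relation} together say that
\begin{equation}\label{tensor}
\sum_i\sum_{n_1,\dots,n_k\geqslant1}\varphi_i^{n_1}\otimes\dots\otimes\varphi_i^{n_k}\otimes S_{i,n}=0
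\end{equation}
for certain $S_{i,n}\in\widehat M_k$, the tensor products being over $\QQ$. By Lemma \ref{detect}, the symbols $T_{i,j'}$ with $j'>j$ contribute nothing. Fix a surjection $\pi:[j]\to[k]$ and put $n_b=|\pi^{-1}(b)|$. For this $n$, only $j'=j$ contributes, and symmetry gives
\[
S_{i,n}=\frac{j!}{n_1!\cdots n_k!}\,c_\pi(T_{i,j})\quad(i\in B_j),\qquad S_{i,n}=0\quad(i\notin B_j).
\]

Transferability implies that $\phi_i^l\mapsto\psi_i^l$ extends to a linear map on the rational span of the powers $\phi_i^l$. Applying this map to each of the first $k$ tensor factors, we see that \eqref{tensor} holds with $\varphi=\psi$ in either case. The $\psi_i$ are linear forms, so we can take the part of multidegree $(n_1,\dots,n_k)$. Multiplying the first $k$ factors together then gives
\[
\sum_{i\in B_j}\psi_i^j\otimes c_\pi(T_{i,j})=0.
\]
By the choice of $B_j$, every $c_\pi(T_{i,j})$ vanishes. Since $\pi$ was arbitrary, Lemma \ref{detect} shows that no $T_{i,j}$ has arity $k$. This contradiction proves the theorem. \qed

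\subsection{Proof of Lemma \ref{reduction}}
For $\sigma_1,\dots,\sigma_t\in\Sigma_j(\FF)$, call $\prod_ig_i\circ\psi_i$ a \emph{product of type} $(\sigma_i)$ if $g_i\in\sigma_i$ for all $i$.

\emph{Step 1: frames.} Let $\sigma\in\Sigma_j(\FF)$ be nonzero, and let $\chi$ be a character with symbol $\sigma/j!$. Put
\[
\theta(u)=\EE_x\prod_{\omega\in\{0,1\}^j}\C^{j-|\omega|}\chi(x+\omega\cdot u).
\]
By Lemma \ref{poly}, $\theta$ belongs to a symmetric symbol $T$ on the unsplit space $\FF^j$ whose pullback under $x\mapsto(x,\dots,x)$ is $\sigma$. It is a character, since $\|\theta\|_2^2=\|\chi\|_{U^{j+1}}^{2^{j+1}}$. It is also admissible on the split space, being an autocorrelation in each variable. By Lemma \ref{gowers} it correlates with a $j$-form, so $T\in M_j$. Therefore the functions $x\mapsto\Xi_T(x+r_1,\dots,x+r_j)$, $r\in\FF^j$, form a frame for $\sigma$.

\emph{Step 2: removing a relation.} Suppose that $\sum_i\psi_i^*\sigma_i=0$. We claim that every product $\Pi$ of type $(\sigma_i)$ is a tame average of products $\prod_ib_i\circ\psi_i$ with $b_i\in\B_{j-1}$.

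Let $N=\prod_{l=1}^{j-1}(2^j-2^l)$. By translating characters, choose a product $\Pi'$ of type $(\sigma_i/N)$ with significant norm. It lies in $\B_{j-1}$, and it correlates with itself. Suppose that $\Pi'$ correlates with an element of $\B_l$, where $1\leqslant l<j$. Then it correlates with a member $b$ of a symbol of degree $l$. Averaging over $h_0,\dots,h_{2^l}$ shows that for some choice of these shifts,
\[
\Pi'(2w+h_0)\prod_{n=1}^{2^l}\ol{\Pi'(w+h_n)}
\]
correlates with the same expression formed from $b$. By Lemma \ref{poly}, the latter lies in $\B_{l-1}$, while the former is a product whose type has been multiplied by $2^j-2^l$. Doing this for $l=j-1,\dots,1$ produces a product $\Pi''$ of type $(\sigma_i)$ with significant mean. The identity $\Pi\cdot\ol{\EE\Pi''}=\EE_h\Pi\,\ol{\tau_h\Pi''}$ proves the claim.

\emph{Step 3: induction.} A product $\prod_if_i\circ\psi_i$ with $f_i\in\B_j$ is generated by products of various types $(\sigma_i)$. By Lemma \ref{poly}, a rational relation among the powers $\psi_i^j$ holds also among the maps $\psi_i^*$ on $\Sigma_j(\FF)$. Hence there are $\sigma_i'$, equal to zero for $i\notin B_j$, with $\sum_i\psi_i^*(\sigma_i-\sigma_i')=0$. Insert the frames of Step 1 for the nonzero $\sigma_i'$, as in the proof of Lemma \ref{basic}(v). This writes a product of type $(\sigma_i)$ as a tame average of terms, each consisting of factors of the form appearing at level $j$ in \eqref{redprod} and a product of type $(\sigma_i-\sigma_i')$. Step 2 lowers the latter to $\B_{j-1}$. Repeating this for $j=s,\dots,1$ proves the lemma. \qed

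\subsection{Proof of Lemma \ref{equi}}
Averages over $w\in\FF^L$ and over $w\in(\FF^\times)^L$ differ by a tame multiple of $1/q$, so we pass freely between them. On $(\FF^\times)^L$ we use multiplicative differences. For a \emph{direction} $\beta\in\ZZ^L$ and $\mu\in\FF^\times$, put
\[
\nabla_{\beta,\mu}g(w)=g(w)\ol{g(\mu^\beta w)}.
\]
Suppose that $gb_1\cdots b_n$ has significant mean, and that $b_l$ is invariant under all the maps $w\mapsto\mu^{\beta_l}w$. Then
\begin{equation}\label{diff}
\nabla_{\beta_1,\mu_1}\cdots\nabla_{\beta_n,\mu_n}g\ \text{ has significant mean for many }(\mu_1,\dots,\mu_n).
\end{equation}
To see this, replace $w$ by $\mu_1^{\beta_1}\cdots\mu_n^{\beta_n}w$ and use the box norm in $(\mu_l)$. We may always add further directions by taking $b_l=1$.

For a tuple $\ee=(e_1,\dots,e_m)$ of exponent vectors, write $w^\ee=(w^{e_1},\dots,w^{e_m})$. If $\theta\in T$, the differences in \eqref{diff} turn $\theta(w^\ee)$ into $\theta'(w^\ee)$, where
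\[
\theta'\in\E_\ee T,\qquad\E_\ee=\prod_l\big(1-\mu_l^{(e_1\cdot\beta_l,\dots,e_m\cdot\beta_l)}\big)\in R_m.
\]
Let $\pi\ee$ be the tuple of sums $\sum_{\pi(a)=b}e_a$. Then $\pi(\E_\ee)=\E_{\pi\ee}$.

Given a linearly independent $k$-tuple $\alpha$, call a direction \emph{good} if it is not orthogonal to all of $\alpha_1,\dots,\alpha_k$. We record three facts.
\begin{enumerate}
\item[(D1)] For any vectors spanning a space of dimension less than $k$, some good direction is orthogonal to all of them.
\item[(D2)] Given $N$ and finitely many tuples $\ee$, there is a list of good directions for which $\E_\ee\in J_{k-1}^N$ for all these tuples and all $(\mu_l)$. Indeed, if $\pi$ has fewer than $k$ blocks, a direction orthogonal to the entries of $\pi\ee$ contributes a factor in $I_\pi$.
\item[(D3)] If all directions are good and $S\in\widehat M_k$ is nonzero, we can choose $(\mu_l)$ in \eqref{diff} with $\E_\alpha S\ne0$. This is Lemma \ref{generic}.
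\end{enumerate}

We first treat $k$-forms evaluated at monomials.

\begin{lemma}\label{monomial}
Let $\ee$ run over finitely many $k$-tuples of exponent vectors, none a permutation of another, and let $\eta_\ee\in S_\ee\in M_k$. If $\prod_\ee\eta_\ee(w^\ee)$ has significant mean, then $S_\ee\in M_k^0$ for each linearly independent tuple $\ee$.
\end{lemma}

\begin{proof}
Suppose not. Among the independent tuples with $S_\ee\notin M_k^0$, choose one, $\alpha$, of largest total degree $n$. Take differences as in (D2) and (D3). Since $J_{k-1}\subset D$, all symbols that were in $M_k^0$ become zero, while the symbol at $\alpha$ stays outside $M_k^0$. By Lemma \ref{expand}(i), we may replace the forms with zero symbol by products of forms in fewer than $k$ variables. Each of these new factors is invariant in a good direction by (D1), and so is each form at a dependent tuple. A second application of \eqref{diff} and (D3) removes them all. We may thus assume that all tuples are independent and have total degree at most $n$, and that $S_\alpha\notin M_k^0$.

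For a tuple of total degree $n'$, choose $i_\ee:[n']\to[L]$ and a surjection $\pi_\ee:[n']\to[k]$ with $w^{e_b}=\prod_{\pi_\ee(a)=b}w_{i_\ee(a)}$. By Lemma \ref{iota}, $\eta_\ee(w^\ee)$ is an $n'$-form composed with a linear map. It lies in $\B_{n-1}$ of the unsplit space $\FF^L$ if $n'<n$. Lemma \ref{basic}(iv) therefore gives
\[
\sum_{\ee\text{ of degree }n}(\iota_{\pi_\ee}S_\ee)(w_{i_\ee(1)},\dots,w_{i_\ee(n)})=0.
\]
For $Y\subset[n]$, substitute $w_l=\sum_{a\in Y,\,i_\alpha(a)=l}u_a$, and take the alternating sum over $Y$. By additivity, only the terms involving every $u_a$ remain. We obtain a vanishing sum in $M_n$ of terms $\iota_{\pi'}S_\ee$, each with coefficient $+1$, where
\[
w^{e_b}=\prod_{\pi'(a)=b}w_{i_\alpha(a)}\qquad(b\in[k]).
\]
The term $\iota_{\pi_\alpha}S_\alpha$ occurs. If $\pi'$ has the same fibres as $\pi_\alpha$, then $\ee$ is a permutation of $\alpha$. Hence $\ee=\alpha$, and $\pi'=\pi_\alpha$ because the entries of $\alpha$ are distinct. Applying $c_{\pi_\alpha}$ and \eqref{comp}, we find that a positive multiple of $S_\alpha$ lies in $M_k^0$. This is a contradiction.
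\end{proof}

\begin{proof}[Proof of Lemma \ref{equi}]
Replace $w$ by a sum of $k$ independent copies of $w$, and regard $\alpha_b$ as an exponent in the $b$-th copy. This changes neither the mean nor the coefficients in \eqref{relation}. So we may assume that $\alpha=(\alpha_1,\dots,\alpha_k)$ is linearly independent. Let $S$ be the left side of \eqref{relation}, and suppose that $S\ne0$.

Expand each $\Xi_{T_i}$, with separate variables $\lambda$ for different $i$. We obtain a significant average over $(w,\lambda)$, with one factor for each $i$ and each term $n$ of \eqref{mover}. Write $A_{i,a}=\sum_eA_{i,a,e}w^e$, over a fixed finite set of exponents $e$. Consider the split space whose $a$-th slot has coordinates $v_{a,e}$, for $a\in[m_i]$. The factor indexed by $(i,n)$ is obtained from
\begin{equation}\label{factor}
\Theta_{T_i}\Big(\Big(\sum_eA_{i,a,e}v_{a,e}\Big)_{a}\Big)^{[\epsilon_n]}
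\end{equation}
by substituting $v_{a,e}=\lambda_a^{(n)}w^e$. Put $A_{i,\ee}=\bigotimes_aA_{i,a,e_a}$ and $v_\ee=(v_{a,e_a})_a$. The symbol of \eqref{factor} is $\epsilon_n\sum_\ee(A_{i,\ee}T_i)(v_\ee)$.

\emph{Step 1: passing to $k$-forms.} Take differences in $w$ alone, as in (D2) and (D3), so that $\E_\alpha S\ne0$. This replaces \eqref{factor} by a function on the same split space, independent of $\lambda$, with symbol $\epsilon_n\sum_\ee(\E_\ee A_{i,\ee}T_i)(v_\ee)$. By Lemma \ref{arity}(iii),
\[
\E_\ee A_{i,\ee}T_i=\sum_\pi\iota_\pi S_{i,\ee,\pi},
\]
with one surjection $\pi$ for each partition of $[m_i]$ into $k$ blocks. If $T_i$ has arity less than $k$, the left side is zero and we take the sum to be empty. Order the blocks so that any two tuples among $\alpha$ and the $\pi\ee$ that are permutations of each other are equal. By \eqref{comp}, the image of $S_{i,\ee,\pi}$ in $\widehat M_k$ is $\E_{\pi\ee}\pi(A_{i,\ee})c_\pi(T_i)$. With Lemma \ref{detect} for the empty sums, this gives
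\begin{equation}\label{target}
\sum_{i,\ee,\pi:\ \pi\ee=\alpha}S_{i,\ee,\pi}=\E_\alpha S\ne0\quad\text{in }\widehat M_k.
\end{equation}

By Lemmas \ref{basic}(v), \ref{iota} and \ref{expand}(i), we may replace the factor indexed by $(i,n)$ by a product of
\begin{itemize}
\item \emph{main factors} $\eta(v_\ee^\pi)$ with $\eta\in\epsilon_nS_{i,\ee,\pi}$, one for each $(\ee,\pi)$;
\item \emph{error factors}, each depending only on coordinates $(v_{a,e_a})_{a\in X}$ for some proper subset $X\subset[m_i]$.
\end{itemize}
The average over $(w,\lambda)$ remains significant. Fix $(i,\ee,\pi)$ and multiply the corresponding main factors over all $n$. For every value of $\lambda$, the result is a $k$-form evaluated at $w^{\pi\ee}$. By (M2) its symbol is
\begin{equation}\label{constant}
\sum_n\epsilon_n\pi(\lambda^{(n)})S_{i,\ee,\pi}=S_{i,\ee,\pi}.
\end{equation}

\emph{Step 2: removing the errors.} An error factor is a function of $(\lambda_a^{(n)}w^{e_a})_{a\in X}$. Since $X$ is a proper subset, (M3) shows that at most $k-1$ components of $G_n$ lie inside $X$. By (D1), choose a good direction $\beta$ orthogonal to $\sum_{a\in Z}e_a$ for every such component $Z$. There is then $\gamma\in\ZZ^{m_i}$ that has sum zero on every component and satisfies $\gamma_a=-e_a\cdot\beta$ for $a\in X$.

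Such a $\gamma$ is an integer combination of differences of unit vectors along edges of $G_n$. Hence some direction $\beta'$ in the variables $\lambda$ multiplies $\lambda^{(n)}$ by $\mu^\gamma$. The error factor is invariant in the direction $(\beta,\beta')$.

Apply \eqref{diff} in the variables $(w,\lambda)$ to remove all the error factors, and denote the resulting multipliers by $\E'_{\pi\ee}$. Since \eqref{constant} does not depend on $\lambda$, the shifts of $\lambda$ have no effect on the symbols. By Lemma \ref{generic}, we can arrange that $\E_\alpha'\E_\alpha S\ne0$. Now fix $\lambda$ so that the mean over $w$ is significant, and merge the forms evaluated at equal tuples. We obtain a product as in Lemma \ref{monomial}. By \eqref{target}, its symbol at $\alpha$ lies outside $M_k^0$. This contradiction proves Lemma \ref{equi}, and completes the proof of Theorem \ref{counting}.
\end{proof}

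\section{Further discussion}

The absence of derivations, used in Lemma \ref{reduced}, is essential: Theorem \ref{counting} fails over the ring $\FF_p[\epsilon]/(\epsilon^2)$. Let $g=y+y^5$, and let $Q_1,Q_2,Q_3\in\ZZ[y]$ vanish at $0$ and have derivatives $C,Cg,Cg^2$ for a suitable integer $C\neq0$. The polynomials
\[
1,\ Q_1,\ Q_1^2,\ Q_2,\ Q_1Q_2,\ 11Q_1Q_3-36Q_2^2,\ Q_3,\ Q_2^2,\ Q_2Q_3,\ Q_3^2
\]
have distinct degrees, so Theorem \ref{examples} applies with $\D=\{n:n_1+n_2+n_3\leqslant2\}$. Taking second differences gives integers $c_n$ with $\sum_nc_n(x+n\cdot z)^2=2(z_2^2-z_1z_3)$. For $f_n(a+b\epsilon)=e_p(c_nb^2)$, the polynomial count over the ring equals $1$, because $(Q_2')^2=Q_1'Q_3'$. The linear count is $O(p^{-3/2})$.

Two problems are left open by our argument. First, it proceeds by contradiction, and we have not extracted a value for the exponent $c$ in Theorem \ref{counting}. Second, although transferability is necessary for Theorem \ref{counting}, we do not expect it to be necessary for Theorem \ref{general}. We prove no density bound for progressions that are not transferable, such as $x,x+y,x+2y,x+3y,x+y^2$. For these one needs both a different main term in \eqref{count} and a quasipolynomial lower bound for that term.

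\begin{thebibliography}{GTZ12}

\bibitem[AS25]{AS} D.~Altman and M.~Sawhney. On polynomial progressions via transference. arXiv:2506.13010, 2025.

\bibitem[BC17]{BC} J.~Bourgain and M.-C.~Chang. Nonlinear Roth type theorems in finite fields. \emph{Israel J. Math.}, \textbf{221}:853--867, 2017.

\bibitem[Beh46]{Beh} F.~Behrend. On sets of integers which contain no three terms in arithmetical progression. \emph{Proc. Natl. Acad. Sci. USA}, \textbf{32}:331--332, 1946.

\bibitem[BGS26]{BGS} B.~Bychawski, B.~G{\l}owacki, and I.~Spyrydonov. Further bounds in the polynomial Szemer\'edi theorem. arXiv:2610.12032, 2026.

\bibitem[BL96]{BL} V.~Bergelson and A.~Leibman. Polynomial extensions of van der Waerden's and Szemer\'edi's theorems. \emph{J. Amer. Math. Soc.}, \textbf{9}:725--753, 1996.

\bibitem[CGS25]{CGS} P.~Candela, D.~Gonz\'alez-S\'anchez, and B.~Szegedy. Spectral algorithms in higher-order Fourier analysis. arXiv:2501.12287, 2025.

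\bibitem[DLS20]{DLS} D.~Dong, X.~Li, and W.~Sawin. Improved estimates for polynomial Roth type theorems in finite fields. \emph{J. Anal. Math.}, \textbf{141}:689--705, 2020.

\bibitem[Gow01]{Gow} W.~T.~Gowers. A new proof of Szemer\'edi's theorem. \emph{Geom. Funct. Anal.}, \textbf{11}:465--588, 2001.

\bibitem[GT10]{GT} B.~Green and T.~Tao. Linear equations in primes. \emph{Ann. of Math.}, \textbf{171}:1753--1850, 2010.

\bibitem[GTZ12]{GTZ} B.~Green, T.~Tao, and T.~Ziegler. An inverse theorem for the Gowers $U^{s+1}[N]$-norm. \emph{Ann. of Math.}, \textbf{176}:1231--1372, 2012.

\bibitem[Kuc19]{Kuc19} B.~Kuca. Further bounds in the polynomial Szemer\'edi theorem over finite fields. arXiv:1907.08446, 2019.

\bibitem[Kuc20]{Kuc20} B.~Kuca. True complexity of polynomial progressions in finite fields. arXiv:2001.05220, 2020.

\bibitem[Len23]{Len23} J.~Leng. Efficient equidistribution of periodic nilsequences and applications. Preprint, 2023.

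\bibitem[Len24]{Len24} J.~Leng. A quantitative bound for Szemer\'edi's theorem for a complexity one polynomial progression over $\ZZ/N\ZZ$. \emph{Discrete Anal.}, 2024:3.

\bibitem[Man21]{Man} F.~Manners. True complexity and iterated Cauchy--Schwarz. arXiv:2109.05731, 2021.

\bibitem[Ope26]{OAI} OpenAI. Quasipolynomial bounds for arithmetic progressions. Preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Pel18]{Pel18} S.~Peluse. Three-term polynomial progressions in subsets of finite fields. \emph{Israel J. Math.}, \textbf{228}:379--405, 2018.

\bibitem[Pel19]{Pel19} S.~Peluse. On the polynomial Szemer\'edi theorem in finite fields. \emph{Duke Math. J.}, \textbf{168}:749--774, 2019.

\bibitem[Pel20]{Pel20} S.~Peluse. Bounds for sets with no polynomial progressions. \emph{Forum Math. Pi}, \textbf{8}:e16, 2020.

\bibitem[Pre17]{Pre} S.~Prendiville. Quantitative bounds in the polynomial Szemer\'edi theorem: the homogeneous case. \emph{Discrete Anal.}, 2017:5.

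\bibitem[Sze12]{Sze} B.~Szegedy. On higher order Fourier analysis. arXiv:1203.2260, 2012.

\bibitem[Var59]{Var} P.~Varnavides. On certain sets of positive density. \emph{J. London Math. Soc.}, \textbf{34}:358--360, 1959.

\end{thebibliography}

\end{document}
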